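\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[centering]{geometry}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}

\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\n}{\wt{\nabla}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eu}{g_{\mathrm{eu}}}
\newcommand{\leads}{\rightsquigarrow}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}\medskip\par\noindent}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
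\DeclareMathOperator{\id}{id}

\title{Ricci flow on arbitrary open manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every smooth metric on a connected noncompact manifold of dimension at least three is the initial value of a smooth, in general incomplete, Ricci flow which exists for all time. No assumption is made on the curvature. With the theorems of Hamilton and of Giesen and Topping, it follows that every connected Riemannian manifold admits a Ricci flow for a short time. The flow can be made to follow any prescribed path of metrics up to open embeddings, and it satisfies a Runge approximation theorem. On a domain in $\R^n$ it can be chosen to have a dense orbit in the space of all metrics.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the main results}\label{intro}

Let $(M,g_0)$ be a smooth $n$-dimensional Riemannian manifold without boundary. A Ricci flow starting at $g_0$ is a family of Riemannian metrics $g(t)$, smooth on $M\times[0,T]$ or on $M\times[0,\infty)$, such that
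\begin{equation}\label{RF}
\p_t g(t)=-2\Ric(g(t)),\qquad g(0)=g_0 .
\end{equation}
Neither $g_0$ nor $g(t)$ is required to be complete. We call $M$ \emph{open} if it is connected and noncompact. Our first result solves \eqref{RF} on open manifolds for arbitrary initial data.

\begin{theo}\label{main}
Let $M$ be open, $n\ge3$, and let $g_0$ be any smooth metric on $M$. Then \eqref{RF} has a smooth solution on $M\times[0,\infty)$. Given $\delta>0$, the solution can be chosen such that
\begin{equation}\label{equiv}
e^{-\delta}\,\Psi_t^*g_0\le g(t)\le e^{\delta}\,\Psi_t^*g_0\qquad\text{on }M\times[0,\infty),
\end{equation}
where $\Psi_t:M\to M$ are open embeddings, continuous and piecewise smooth in $t$, with $\Psi_0=\id$.
\end{theo}

Closed manifolds are covered by Hamilton \cite{ham} and arbitrary surfaces by Giesen and Topping \cite{GT}. Hence short time existence holds without any hypothesis.

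\begin{cor}\label{short}
On every connected Riemannian manifold, \eqref{RF} has a smooth solution on $M\times[0,T]$ for some $T>0$.
\end{cor}

\begin{rem}\label{sharp}
Theorem \ref{main} fails for $n=2$. For a conformal metric of finite area on $\mathbb C$, the flow of \cite{GT} lies above every other solution, and its area tends to zero in finite time. For $n\geq 3$ one cannot in general ask for a complete solution. By Chen \cite{chen}, the only complete flow starting at the round cylinder $S^2\times\R$ is the shrinking cylinder. For the same reason, the maps $\Psi_t$ in \eqref{equiv} cannot in general be diffeomorphisms.
\end{rem}

We deduce Theorem \ref{main} from an approximation theorem. A compact, possibly empty, set $A\subset M$ is called \emph{admissible} if no component of $M\setminus A$ is relatively compact in $M$.

\begin{theo}\label{flex}
Let $M$ be open, $n\ge3$, and let $\wt g(t)$, $t\in[0,T]$, be any smooth family of metrics on $M$ which is a Ricci flow near an admissible set $A$. Fix $\delta>0$, $m\in\mathbb N$ and a continuous function $\eta:M\to(0,\infty)$. Then there are a Ricci flow $g(t)$ on $M\times[0,T]$ with $g(0)=\wt g(0)$, and a smooth family of open embeddings $\Psi_t:M\to M$ with $\Psi_0=\id$, such that
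\begin{enumerate}
\item $\|g-\wt g\|_{C^m(A\times[0,T])}\le\delta$;
\item $e^{-\delta}\,\Psi_t^*\wt g(t)\le g(t)\le e^{\delta}\,\Psi_t^*\wt g(t)$ on $M\times[0,T]$;
\item $g(T)=\Psi_T^*g_1$ for a smooth metric $g_1$ on $M$ with $\sum_{i\le m}|\n^i(g_1-\wt g(T))|\le\eta$, where the norm and the connection are those of $\wt g(T)$.
\end{enumerate}
\end{theo}

Thus the Ricci flow obeys an $h$-principle and a Runge theorem on open manifolds. One consequence is that curvature conditions can be reversed at will.

\begin{cor}\label{curv}
Let $(M,g_0)$ be open, $n\ge3$, and $T>0$. There is a solution of \eqref{RF} such that $g(T)$ has negative sectional curvature everywhere, and another one such that $g(T)$ has positive sectional curvature everywhere.
\end{cor}

On Euclidean domains we can approximately prescribe the final metric itself, without an embedding, if we are allowed to choose the time.

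\begin{theo}\label{dense}
Let $M\subset\R^n$ be a connected open set, $n\ge3$, and let $g_0$ be any smooth metric on $M$. There is a solution of \eqref{RF} on $M\times[0,\infty)$ such that $\{g(t):t\ge0\}$ is dense in the space of all smooth metrics on $M$, with the topology of locally smooth convergence.
\end{theo}

Shi \cite{shi} solved \eqref{RF} for complete metrics of bounded curvature. Marxen and Vertman \cite{MV} removed completeness. For any metric of bounded curvature they construct a short time Ricci de Turck flow which stays uniformly equivalent to the initial metric. They ask in \cite[\S 7]{MV} whether arbitrary incomplete manifolds can be evolved without a curvature bound, and whether the tensor maximum principle extends to the incomplete setting. Theorem \ref{main} answers the first question affirmatively, with the Ricci flow itself and with \eqref{equiv} in place of uniform equivalence. Corollary \ref{curv} shows that a positive answer to the second requires a restriction on the class of solutions. Unlike the flow in \cite{MV}, our flows come with no curvature estimates.

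For $n\ge3$ and unbounded curvature, existence on a uniform time interval has been proved under various geometric hypotheses, see for instance \cite{CW,Hoc,BCW,ST,Lai}. For an arbitrary metric, Hochard \cite[Theorem 2.2]{Hoc} obtains a flow on a neighborhood of $M\times\{0\}$ in space-time, whose lifespan may tend to zero at infinity. A uniform lifespan was not expected. Topping \cite[\S 4]{Top14}, \cite[Example 4]{Top20} conjectured that a chain of three-spheres joined by thinner and thinner necks admits no smooth Ricci flow, even for a short time. If completeness of the flow is not required, Theorem \ref{main} disproves this. It says nothing against the conjecture for complete flows, for which Chen and Gu \cite{CG} proved a version under a noncollapsing assumption. Theorem \ref{dense} should be compared with the recent theorem of Huang and Peng \cite{HP}, due to Chen \cite{chen} for $n\le 3$, that a complete Ricci flow starting at Euclidean space is stationary.

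\medskip

The proof rests on the following mechanism. Any path of metrics is a Ricci flow with a forcing term. We concentrate this term in a lattice of very small holes, which changes the metric only slightly. In each hole we then place an additional source with zero integral. It has a negligible effect far away, but its de Turck vector field pushes points away from the hole. Trajectories of this vector field therefore never meet the forcing, and pulling back along them gives an exact Ricci flow. Since the repulsion can beat any given drift, the holes can be brought in from outside a given compact set. The repelling source is carried by circles, and we need $n\ge3$ for these to have codimension at least two.

Several ingredients have models elsewhere. Holes of critical size come from the homogenization theory of Cioranescu and Murat \cite{CM}. Steering particles by harmonic fields goes back to Coron \cite{Cor} and to Glass and Horsin \cite{GH} in fluid control; see \cite{CX} for global controllability of another geometric flow. The passage from approximation to global existence is classical for linear equations \cite{Mal}, and the use of self-embeddings of an open manifold is Gromov's \cite{Gro}. In \S\ref{dense-section} we adapt an argument of Anders\'en and Lempert \cite{AL}.

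\medskip

In \S\ref{review} we recall the de Turck trick, allowing for a forcing term and a drift. \S\ref{apriori} contains a priori estimates near approximate solutions with large second derivatives. We build the repelling source in \S\ref{model} and use it in \S\ref{holes} on closed manifolds. Theorems \ref{flex} and \ref{main} and Corollary \ref{curv} are proved in \S\ref{main-section}, and Theorem \ref{dense} in \S\ref{dense-section}.

\medskip

\textit{Notation:} From now on $n\ge3$, and $N$ is a closed $n$-manifold. A tilde marks background objects. The connection $\n$ and the norm $|\cdot|$ belong to $\wt g(t)$. We write $\p^j$ for spatial coordinate derivatives of order $j$, and $\eu$ for the Euclidean metric. Smooth convergence on a set means uniform convergence of each derivative on that set. The constants $c,C>0$ may change from line to line.

\section{Review of the de Turck trick}\label{review}

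A \emph{pair} $(g,X)$ consists of a smooth family of metrics and a smooth family of vector fields, parametrized by $t\in[0,T]$. Its \emph{defect} is
\[
\cE(g,X):=\p_tg+2\Ric(g)+\mathcal L_Xg ,
\]
and its \emph{trajectories} are the solutions of $\dot x=X(x,t)$. Let $\psi_t$ be a smooth family of diffeomorphisms, with $\p_t\psi_t=Z\circ\psi_t$. The pullback of the pair is $(\psi_t^*g,\psi_t^*(X-Z))$. Its trajectories are mapped by $\psi_t$ to those of $X$, and
\begin{equation}\label{pullback}
\cE\bigl(\psi_t^*g,\psi_t^*(X-Z)\bigr)=\psi_t^*\,\cE(g,X).
\end{equation}
The case $Z=X$ gives the following observation. \emph{Let $\Phi_t$ be the flow of $X$, normalized by $\Phi_{t_*}=\id$. If the defect vanishes along all trajectories which lie in an open set $K$ at time $t_*$, then $\Phi_t^*g(t)$ is a Ricci flow on $K$.}

Fix a background pair $(\wt g,\wt X)$ with defect $E$. For a family $h$ of symmetric $2$-tensors with $|h|<1$, the de Turck vector field \cite{DeT} of $g=\wt g+h$ is
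\begin{equation}\label{V}
V(h)^k=g^{ij}\bigl(\Gamma^k_{ij}(g)-\Gamma^k_{ij}(\wt g)\bigr)
=g^{kl}g^{ij}\Bigl(\n_ih_{jl}-\tfrac12\n_lh_{ij}\Bigr).
\end{equation}
We call $(\wt g+h,\wt X-V(h))$ the \emph{pair of $h$} and write its defect as $E+P(h)$. By \cite[Lemma 2.1]{shi}, applied at each fixed time, $-2\Ric(g)+\mathcal L_Vg$ equals $g^{ab}\n_a\n_bg$ up to terms of order at most one. Hence
\begin{equation}\label{P}
P(h)=\p_th-\n_a\bigl(g^{ab}\n_bh\bigr)+Q(h,\n h),
\end{equation}
where $Q$ is a smooth function of $(x,t,h,\n h)$. Since $P(0)=0$, we have $Q(0,0)=0$. The operator $P$ is strictly parabolic with scalar principal symbol, so on a closed manifold we have short time existence and continuous dependence on the data.

We shall use the Schauder estimate for scalar equations in divergence form. For $0<\alpha<1$, let $\|\cdot\|_\alpha$ be the $\alpha$-H\"older norm with respect to the parabolic distance $|x-x'|+|t-t'|^{1/2}$.

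\begin{theo}[\cite{Lie}, Theorem 4.8]\label{schauder}
Let $w$, with $w$ and $\p w$ of finite H\"older norm, be a weak solution of
\[
\p_tw-\p_a(g^{ab}\p_bw)=\p_aF^a+f\qquad\text{on }B_2\times(-4,0],
\]
where $(g^{ab})\ge\Lambda^{-1}I$ and $\|g^{ab}\|_\alpha\le\Lambda$. Then
\[
\|w\|_\alpha+\|\p w\|_\alpha\le C(n,\alpha,\Lambda)\bigl(\sup|w|+\|F\|_\alpha+\sup|f|\bigr),
\]
with the norms on the left taken over $B_1\times(-1,0]$.
\end{theo}

If the equation holds for $t\ge0$, and $w$ and $F$ vanish at $t=0$, the estimate applies up to $t=0$. Indeed, we may extend $w,F,f$ by zero and $g^{ab}$ constantly to negative times.

\section{A priori estimates near approximate solutions}\label{apriori}

Our approximate solutions will have bounded first derivatives and large second derivatives. We must correct them by a term which is small in $C^1$, since the first derivatives determine the de Turck vector field.

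\begin{lem}\label{stab}
Fix a background pair on $N\times[0,T]$ and constants $\Lambda,\kappa>0$. Let $r_k\to0$ be positive numbers, and let $h_k,f_k$ be smooth families of symmetric $2$-tensors with
\begin{equation}\label{hyp}
\begin{split}
&r_k^{-1}|h_k|+|\n h_k|+r_k|\n^2h_k|+r_k|\p_th_k|+r_k^2|\p_t\n h_k|\le\Lambda,\\
&|f_k|\le\Lambda,\qquad \int_0^T\|f_k(t)\|_{H^{-1}}^2\,dt\le\Lambda r_k^{2\kappa}.
\end{split}
\end{equation}
Then for large $k$ there is a smooth solution $u_k$ on $N\times[0,T]$ of
\begin{equation}\label{corr}
P(h_k+u_k)=P(h_k)+f_k,\qquad u_k(0)=0,
\end{equation}
with the following properties.
\begin{enumerate}
\item $u_k\to0$ and $\n u_k\to0$ uniformly.
\item Suppose that on a relatively open set $\mathcal U\subset N\times[0,T]$ we have $h_k=0$, and each spatial derivative of $f_k$ is bounded independently of $k$. Then each spatial derivative of $u_k$ tends to zero locally uniformly on $\mathcal U$. If moreover $f_k=0$ on $\mathcal U$, then $u_k\to0$ locally smoothly on $\mathcal U$.
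\end{enumerate}
\end{lem}

\begin{rem}\label{L2}
If $h_k=0$ and $f_k$ is uniformly bounded and tends to zero in $L^2(N\times[0,T])$, then \eqref{hyp} holds for a suitable sequence $r_k$.
\end{rem}

\begin{proof}[Proof of Lemma \ref{stab}]
We drop the index $k$ and assume $|h|\le1/4$. Let $u$ be the maximal smooth solution of \eqref{corr}. We work on an interval $[0,t_1]$ on which
\begin{equation}\label{boot}
|u|\le 1/4,\qquad|\n u|\le1 .
\end{equation}
In the first two steps, constants are independent of $k$ and $t_1$. Put $g=\wt g+h+u$ and $\hat g=\wt g+h$. By \eqref{P},
\begin{equation}\label{ueq}
\p_tu-\n_a(g^{ab}\n_bu)=\n_aF^a+q+f,\qquad F^a:=(g^{ab}-\hat g^{ab})\n_bh,
\end{equation}
where $q=Q(h,\n h)-Q(h+u,\n h+\n u)$. Thus $|F|\le C|u|$ and $|q|\le C(|u|+|\n u|)$.

\step{Step 1: Estimate $u$.}
We pair \eqref{ueq} with $u$, integrate by parts and absorb the gradient terms. This gives
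\[
\frac{d}{dt}\|u\|_{L^2}^2\le C\|u\|_{L^2}^2+C\|f\|_{H^{-1}}^2 ,
\]
so $\|u(t)\|_{L^2}\le Cr^\kappa$. By \eqref{boot} we have $\sup|u(t)|^{n+2}\le C\|u(t)\|_{L^2}^2$. Hence
\begin{equation}\label{sup}
|u|\le Cr^\gamma,\qquad\gamma:=\frac{2\kappa}{n+2}.
\end{equation}

\step{Step 2: Estimate $\n u$.}
In the charts of a fixed finite atlas, each component of $u$ satisfies
\[
\p_tu-\p_a(g^{ab}\p_bu)=\p_aF^a+f',\qquad |f'|\le C .
\]
The spatial mollification $u_\lambda$ of $u$ at scale $\lambda$ therefore obeys $|\p_tu_\lambda|\le C/\lambda$ and $|u-u_\lambda|\le C\lambda$. Taking $\lambda=|t-t'|^{1/2}$, we see that $u$ is uniformly Lipschitz for the parabolic distance. So is $h$, because $|\n h|\le\Lambda$ and
\[
|h(x,t)-h(x,t')|\le C\min\{r,|t-t'|/r\}\le C|t-t'|^{1/2}.
\]
Set $\alpha:=\gamma/(1+\gamma)$, so that $\gamma(1-\alpha)=\alpha$. Interpolating with \eqref{sup} and \eqref{hyp}, we find
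\[
\|g^{-1}\|_\alpha+\|\hat g^{-1}\|_\alpha\le C,\qquad \|u\|_\alpha\le Cr^{\alpha},\qquad\|\n h\|_\alpha\le Cr^{-\alpha}.
\]
As $g^{-1}-\hat g^{-1}=-g^{-1}u\,\hat g^{-1}$, it follows that $\|F\|_\alpha\le C$. Theorem \ref{schauder} gives $\|\p u\|_\alpha\le C$. Interpolating once more with \eqref{sup}, we obtain
\[
|\n u|\le Cr^{\gamma\alpha/(1+\alpha)} .
\]
For large $k$, this and \eqref{sup} improve strictly on \eqref{boot}. By continuity, all the above estimates hold on the whole interval of existence.

\step{Step 3: Estimate higher derivatives and conclude the proof.}
Differentiate \eqref{ueq} $j\ge1$ times in space. The components $w$ of $\p^ju$ satisfy
\[
\p_tw-\p_a(g^{ab}\p_bw)=\p_aF_j^a+\p^jf .
\]
Here $F_j$ is a smooth function of $(x,t,u,\dots,\p^ju)$, determined by $h$ and the background, and it vanishes at $t=0$. By Theorem \ref{schauder}, H\"older bounds for $u,\dots,\p^ju$ imply a H\"older bound for $\p^{j+1}u$ on a smaller set. For fixed $k$, induction bounds all spatial derivatives of $u$, so $u$ exists on $[0,T]$. This proves existence and (1).

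On compact subsets of $\mathcal U$ the same bounds are independent of $k$. Interpolation with \eqref{sup} then shows that all spatial derivatives tend to zero. If $f=0$ on $\mathcal U$, the equation $P(u)=0$ gives the same for time derivatives.
\end{proof}

\section{A repelling source in Euclidean space}\label{model}

Let $G(y)=c_n|y|^{2-n}$ be the Green function of $-\Delta$ on $\R^n$. By \eqref{V}, the linearization of $V$ at the Euclidean metric is
\begin{equation}\label{linV}
H\mapsto\diver H-\tfrac12\nabla\tr H,\qquad(\diver H)_i=\p_jH_{ij}.
\end{equation}
A trace-free perturbation $H$ thus moves trajectories with velocity $-\diver H$, to first order.

\begin{lem}\label{source}
There exist a compact set $\cB\subset\R^n$ with smooth boundary, containing $0$ in its interior, and a smooth field $J$ of trace-free symmetric matrices, supported in the interior of $\cB$, such that
\[
\int_{\R^n}J=0,\qquad-\diver(G*J)\cdot\nu\ge2\quad\text{on }\p\cB .
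\]
Here $\nu$ is the outer unit normal.
\end{lem}

Before proving the lemma, we show that such a source can be switched on and off.

\begin{cor}\label{switch}
There are constants $s_0>1$ and $C_j$ with the following property. For each $\ell>2s_0$ there exist $\theta\in C_c^\infty(0,\ell)$ and a smooth trace-free symmetric field $H(y,s)$ on $\R^n\times[0,\infty)$ such that
\begin{gather}
(\p_s-\Delta)H=\theta(s)J,\qquad H(\cdot,0)=0,\label{H1}\\
|\p^jH|\le C_j(1+|y|)^{1-n-j},\qquad|\p^j\p_sH|\le C_j\qquad(j\ge0),\label{H2}\\
-\diver H\cdot\nu\ge1\quad\text{on }\p\cB\times[s_0,\ell-s_0].\label{H3}
\end{gather}
\end{cor}

\begin{proof}[Proof of Corollary \ref{switch}]
Choose $0\le\theta\le1$ with $\theta=1$ on $[1,\ell-1]$, and put
\[
H(\cdot,s):=\int_0^\infty\theta(s-\lambda)\,e^{\lambda\Delta}J\,d\lambda .
\]
Then \eqref{H1} holds. The $j$-th derivatives of the heat kernel are $O((|y|+\sqrt\lambda)^{-n-j})$. Since $J$ is smooth, compactly supported and of integral zero, we gain one order:
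\[
|\p^je^{\lambda\Delta}J|(y)\le C(1+|y|+\sqrt\lambda)^{-n-1-j}.
\]
Integration in $\lambda$ gives the first bound in \eqref{H2}, and the second follows from \eqref{H1}. For $s\in[s_0,\ell-s_0]$ we have $\theta(s-\lambda)=1$ whenever $0\le\lambda\le s_0-1$. As $G*J=\int_0^\infty e^{\lambda\Delta}J\,d\lambda$, we get $|\p H-\p(G*J)|\le C(s_0-1)^{-n/2}$. This proves \eqref{H3} for large $s_0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{source}]
Let $\mathcal C$ be a union of $\binom n2$ disjoint unit circles, one parallel to each coordinate plane, with $0\in\mathcal C$. Let $\tau$ be the unit tangent and $ds$ the arclength measure on $\mathcal C$. Consider the trace-free matrix valued measure
\[
\mu:=(I-n\,\tau\otimes\tau)\,ds .
\]
The length of $\mathcal C$ is $\pi n(n-1)$, and $\int\tau\otimes\tau\,ds=\pi(n-1)I$. Hence $\mu$ has total mass zero.

Parametrize the circles by arclength as $\gamma(s)$. Since $\tau\cdot\nabla G(y-\gamma)=-\frac{d}{ds}G(y-\gamma)$, integration by parts gives, for $y\notin\mathcal C$,
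\[
-\diver(G*\mu)(y)=c_n\int_{\mathcal C}\left((n-2)\frac{y-\gamma}{|y-\gamma|^{n}}+\frac{n\,\gamma''}{|y-\gamma|^{n-2}}\right)ds .
\]
Let $\cB$ be the closed $\sigma$-neighborhood of $\mathcal C$, with $\sigma$ small. A boundary point can be written as $y=\gamma(0)+\sigma\nu$ with $\nu\perp\gamma'(0)$, where $\gamma$ parametrizes the nearest circle. For $|s|\le\pi$, the distance $|y-\gamma(s)|$ is comparable to $\sigma+|s|$, and $(y-\gamma(s))\cdot\nu\ge\sigma-s^2/2$. The other circles contribute a bounded term. Therefore
\begin{align*}
-\diver(G*\mu)\cdot\nu
&\ge c\int_0^\pi\frac{\sigma\,ds}{(\sigma+s)^{n}}-C\int_0^\pi\frac{ds}{(\sigma+s)^{n-2}}-C\\
&\ge c\,\sigma^{2-n}-C\sigma^{3-n}|\log\sigma| .
\end{align*}
As $n\ge3$, we can fix $\sigma$ so small that the right hand side exceeds $2$. Let $\rho$ be a smooth radial function of integral one, supported in $\{|y|\le\sigma/2\}$, and set $J:=\rho*\mu$. By the mean value property,
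\begin{equation}\label{G1}
G_1:=G*\rho\quad\text{satisfies}\quad-\Delta G_1=\rho,\qquad G_1=G\ \text{ for }|y|>\sigma/2 .
\end{equation}
Hence $G*J=G*\mu$ near $\p\cB$, which proves the lemma.
\end{proof}

\section{Concentration of the defect in small holes}\label{holes}

This section contains the main construction. We first treat a defect supported in finitely many balls.

\begin{lem}\label{lattice}
Let $D\subset N$ be a finite union of open coordinate balls with disjoint closures. Suppose that the defect $E$ of the background pair $(\wt g,\wt X)$ has compact support in $D\times(0,T)$. Fix $t_*\in\{0,T\}$. Then there are smooth families $v_k$ of symmetric $2$-tensors on $N\times[0,T]$, with $v_k(0)=0$, such that
\begin{enumerate}
\item $v_k\to0$ uniformly on $N\times[0,T]$, and smoothly near $(N\setminus D)\times[0,T]$ and near $N\times\{T\}$;
\item the defect of the pair of $v_k$ vanishes along each of its trajectories which lies outside $D$ at time $t_*$.
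\end{enumerate}
\end{lem}

No smallness of $E$ or $\wt X$ is assumed. This allows us to move the balls around, and we first derive the resulting statement for arbitrary defects.

\begin{cor}\label{control}
Let $(\wt g,\wt X)$ be any pair on $N\times[0,T]$. Let $A,\cN\subset N$ be compact, possibly empty, sets such that the defect vanishes near $A\times[0,T]$ and $\cN$ has measure zero. Let $U\subset N$ be an open set which meets every component of $N\setminus(A\cup\cN)$. Fix $t_*\in\{0,T\}$. Then there are pairs $(g_k,X_k)$ such that
\begin{enumerate}
\item $g_k(0)=\wt g(0)$, $g_k\to\wt g$ uniformly on $N\times[0,T]$, and $g_k(T)\to\wt g(T)$ smoothly on $N$;
\item $(g_k,X_k)\to(\wt g,\wt X)$ smoothly on $A\times[0,T]$, and $X_k\to\wt X$ uniformly on $\cN\times[0,T]$;
\item $\cE(g_k,X_k)$ vanishes along each trajectory of $X_k$ which lies outside $U$ at time $t_*$.
\end{enumerate}
\end{cor}

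\begin{proof}[Proof of Corollary \ref{control}]
By a diagonal argument, we may first replace the background by pairs which approximate it in the sense of (1) and (2). We do this twice.

Choose $\vartheta_k\in C_c^\infty(0,T)$ with $0\le\vartheta_k\le1$ and $\vartheta_k\to1$ pointwise. Apply Lemma \ref{stab} and Remark \ref{L2} with $h_k=0$ and $f_k=(\vartheta_k-1)E$. Each spatial derivative of $f_k$ is uniformly bounded, and $f_k=0$ near $A\times[0,T]$. Thus the pairs of $u_k$ satisfy (1) and (2), and their defects are $\vartheta_kE$. So we may assume that $E=0$ near $t=0$ and near $t=T$.

Put $O:=N\setminus(A\cup\cN)$. By the Vitali covering theorem, finitely many disjoint closed coordinate balls in $O$ cover $O$ up to a set of arbitrarily small measure. Hence there are smooth functions $0\le\chi_k\le1$, each supported in the interior of such a finite union, with $\chi_k\to1$ in $L^2(O)$. Apply Lemma \ref{stab} with $h_k=0$ and $f_k=(\chi_k-1)E$. These tensors tend to zero in $L^2$, and they vanish near $A\times[0,T]$ and near $t=T$. Again (1) and (2) hold, and the defects are $\chi_kE$. So we may assume that $E$ has compact support in $D\times(0,T)$, with $D$ as in Lemma \ref{lattice} and $\ov D\subset O$.

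Since $U$ meets every component of $O$, an isotopy with compact support in $O$ moves the centres of the balls into $U$. If we precede it by a radial contraction of the balls, it moves all of $D$ into $U$. Reparametrizing time, we get diffeomorphisms $\psi_t$, $t\in[0,T]$, equal to the identity near $A\cup\cN$, such that $\psi_{t_*}(D)\subset U$ and $\psi_t=\id$ whenever $E(t)\not\equiv0$. By \eqref{pullback}, the pullback of the background by $\psi_t$ still has defect $E$. We apply Lemma \ref{lattice} to this pullback and push the resulting pairs forward by $\psi_t$. They satisfy (1), (2) and (3).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lattice}]
The construction depends on a constant $L\in\R$, and on a time $T_1<T$ such that $E=0$ for $t\ge T_1$. Both will be fixed in Step 3, independently of $k$. Let $r=r_k\to0$, and define $\ve$ by
\begin{equation}\label{scales}
\ve^n=r^{n-1},\qquad\text{so that}\qquad r/\ve=r^{1/n}\to0 .
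\end{equation}
The holes will have size $r$ and spacing $\ve$.

\step{Step 1: Construct an approximate solution.}
We work in the coordinates of each ball of $D$ and identify tensors with matrices. For $p\in\ve\mathbb Z^n$ let $W_p$ be the cube of side $\ve$ centred at $p$. We keep only the cubes for which $W_p\times[0,T]$ meets $\supp E$. There are $O(\ve^{-n})$ of them, and for small $r$ they lie in a fixed compact set $D'\subset D$. Let $S_p(t)$ be the positive square root of the matrix $\wt g(p,t)$, and put
\[
z:=S_p(t)(x-p),\qquad y:=z/r,\qquad E_p(t):=(\det S_p)\,S_p^{-1}E(p,t)S_p^{-1}.
\]
Then $\wt g^{ab}(p,t)\p_a\p_b=\Delta_z$. Fix $\zeta\in C_c^\infty(\R^n)$, equal to $1$ near $0$, with support so small that $\zeta(z/\ve)$ is always supported in the interior of $W_p$. Fix a smooth function $0\le\omega(t)\le1$ which equals $1$ on $[0,T_1]$ and vanishes near $T$. Take $H$ and $\theta$ from Corollary \ref{switch} with $\ell=T_1/r^2$, and $G_1$ and $\rho$ from \eqref{G1}. On $W_p$ we define
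\begin{align*}
h&:=r\,\omega(t)\,\zeta(z/\ve)\;S_p\Bigl(L\,H(y,t/r^2)+G_1(y)\,E_p\Bigr)S_p,\\
\Sigma&:=r^{-1}\,S_p\Bigl(L\,\theta(t/r^2)J(y)+\rho(y)\,E_p\Bigr)S_p ,
\end{align*}
and we extend both tensors by zero. They are smooth, and $h(0)=0$. On the support of $\Sigma$ we have $t\le T_1$, the point $y$ lies in a fixed compact subset of the interior of $\cB$, and $\omega\zeta=1$ for small $r$.

Write $\langle y\rangle:=1+|y|$. On $W_p$ we have $r\langle y\rangle\le C\ve$, so \eqref{H2} and \eqref{G1} give
\begin{equation}\label{hbounds}
|\p^jh|\le Cr^{1-j}\langle y\rangle^{2-n-j},\qquad j=0,1,2,
\end{equation}
with $C$ independent of $r$ and $T_1$. Since $|\p_ty|\le C|y|$ at fixed $x$, we also have
\begin{equation}\label{ht}
\p_th=r^{-1}\omega\zeta L\,S_p(\p_sH)S_p+O(r),\qquad\p_t\p h=O(r^{-2}).
\end{equation}
Thus $h$ satisfies the first line of \eqref{hyp}.

\step{Step 2: Estimate the error and correct it.}
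We freeze the coefficients of \eqref{P} at $p$. By \eqref{hbounds},
\[
|P(h)-(\p_th-\Delta_zh)|\le C\Bigl((|x-p|+|h|)|\p^2h|+|\p h|+|h|\Bigr)\le C\langle y\rangle^{1-n}.
\]
By \eqref{H1}, \eqref{G1} and \eqref{ht}, the terms of $\p_th-\Delta_zh$ in which no spatial derivative falls on $\zeta$ add up to $\Sigma+O(r)$. The other terms are supported where $|y|$ is comparable to $\ve/r$. By \eqref{H2} and \eqref{scales}, those containing $H$ are bounded by
\[
C\bigl(r\ve^{-2}(r/\ve)^{n-1}+\ve^{-1}(r/\ve)^n\bigr)\le Cr/\ve .
\]
This is where $\int J=0$ is used. In the same region $rG_1(y)=\ve^2G(z/\ve)$, again by \eqref{scales}. Put $\beta:=G\Delta\zeta+2\nabla G\cdot\nabla\zeta\in C_c^\infty(\R^n)$. The compactly supported distribution $\Delta(\zeta G)$ equals $\beta$ minus the Dirac mass, so $\int\beta=1$. As $\omega=1$ whenever $E_p\ne0$, we arrive at
\[
P(h)=\Sigma-(\det S_p)\,\beta(z/\ve)\,E(p,t)+e,\qquad|e|\le C\bigl(\langle y\rangle^{1-n}+r/\ve\bigr)\quad\text{on }W_p .
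\]
Define the smooth tensor $f:=\Sigma-E-P(h)$. It vanishes outside the cubes, and on $W_p$
\[
f=f_0-e,\qquad f_0:=(\det S_p)\,\beta(z/\ve)\,E(p,t)-E(x,t).
\]
In particular $f$ is uniformly bounded. Since $\langle y\rangle^{2-2n}$ is integrable on $\R^n$,
\[
\|e(t)\|_{L^2}^2\le C\ve^{-n}r^n+C(r/\ve)^2\le Cr^{2/n}.
\]
The coordinate average of the first term of $f_0$ over $W_p$ is $E(p,t)$, so $f_0$ has average $O(\ve)$ on each cube. The Poincar\'e inequality on the cubes then gives $\|f_0(t)\|_{H^{-1}}\le C\ve\le Cr^{1/n}$.

Hence Lemma \ref{stab} applies with $\kappa=1/n$. Let $u$ be the resulting solution and put $v:=h+u$. Then $v(0)=0$, and the defect of the pair of $v$ is
\[
E+P(h)+f=\Sigma .
\]
Both $h$ and $f$ vanish outside $D'\times[0,T]$ and on a fixed neighborhood of $N\times\{T\}$. So assertion (1) follows from Lemma \ref{stab}.

\step{Step 3: Follow the trajectories and conclude the proof.}
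Let $X=\wt X-V(v)$, and let $x(t)$ be a trajectory of $X$. While it lies in $W_p$, consider $y(t)=S_p(t)(x(t)-p)/r$. Where $y\in\cB$, the background metric is $I+O(r)$ in the coordinates $z$. Moreover $v$ and $\n u$ tend to zero uniformly. By \eqref{V} and \eqref{linV}, for $y(t)\in\cB$ and $t\le T_1$,
\begin{equation}\label{ode}
r\dot y=-L\diver H(y,t/r^2)+\Bigl(S_p\wt X-E_p\nabla G_1+\tfrac12(\tr E_p)\nabla G_1\Bigr)+o(1),
\end{equation}
uniformly as $k\to\infty$. The bracket is bounded by a constant $C_0$ independent of $L$, $T_1$ and $k$. We choose
\[
L:=C_0+1\ \text{ if }t_*=0,\qquad L:=-(C_0+1)\ \text{ if }t_*=T .
\]
Measure speeds and distances with $\wt g(0)$. By \eqref{hbounds}, the speed of all trajectories is at most $C_1$ for large $k$, with $C_1$ independent of $T_1$. We fix $T_1$ such that $C_1(T-T_1)$ is less than the distance from $D'$ to $N\setminus D$.

Let $\mathcal I:=[s_0r^2,T_1-s_0r^2]$ and let $k$ be large. By \eqref{H3} and \eqref{ode},
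\begin{equation}\label{transversal}
L\,\dot y\cdot\nu>0\qquad\text{whenever }y(t)\in\p\cB\text{ and }t\in\mathcal I .
\end{equation}
Suppose that the trajectory meets $\supp\Sigma$ at a time $t_1\le T_1$. Then $y(t_1)$ lies in $\cB$, at a definite distance from $\p\cB$. Since $|\dot y|\le C/r$ in $\cB$, it stays in $\cB$ for all $t\in[0,T_1]$ with $|t-t_1|\le s_0r^2$.

If $t_*=0$, we follow the trajectory backwards. By \eqref{transversal} it cannot leave $\cB$ during $\mathcal I$. So $x(t_2)\in D'$ for some $t_2\le s_0r^2$, and the speed bound gives $x(0)\in D$.

If $t_*=T$, we follow it forwards. Again it cannot leave $\cB$ during $\mathcal I$. So $x(t_2)\in D'$ for some $t_2\ge T_1-s_0r^2$, and the choice of $T_1$ gives $x(T)\in D$. This proves assertion (2).
\end{proof}

\section{Proof of the main existence and approximation results}\label{main-section}

Let $M$ be open. We need two elementary facts about admissible sets. First, the complement of a compact smooth domain has finitely many components, and filling in the relatively compact ones makes the domain admissible. So $M$ is exhausted by admissible smooth domains.

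Second, an admissible set $A$ has arbitrarily small admissible neighborhoods. To see this, take a small compact smooth neighborhood $A'$ of $A$. Since $A$ is admissible, each relatively compact component of $M\setminus A'$ is joined, by a path in $M\setminus A$, to a component which is not relatively compact. Now remove thin connected open neighborhoods of these finitely many paths from $A'$.

\subsection{Extension of a flow to a larger compact set}

\begin{lem}\label{extend}
Let $\wt g$ be a smooth family of metrics on $M\times[0,T]$ which is a Ricci flow near an admissible set $A$, and let $B\subset M$ be compact. There are smooth families of symmetric $2$-tensors $w_k(t)$ and of diffeomorphisms $\Phi^k_t$ of $M$, all supported in one compact set, with $w_k(0)=0$ and $\Phi^k_0=\id$, such that
\begin{enumerate}
\item $(\Phi^k_t)^*(\wt g+w_k)$ is a Ricci flow near $B$ for $t\in[0,T]$;
\item $w_k\to0$ uniformly, and $w_k(T)\to0$ smoothly on $M$;
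\item $w_k\to0$ and $\Phi^k\to\id$ smoothly near $A\times[0,T]$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose an admissible neighborhood $A'$ of $A$ near which $\wt g$ is a Ricci flow, and a compact neighborhood $B'$ of $A'\cup B$. Choose compact smooth domains $\Omega,\Omega'\subset M$ with $B'\subset\operatorname{int}\Omega$ and $\Omega\subset\operatorname{int}\Omega'$. Doubling a still larger domain, we embed $\Omega'$ into a closed manifold $N$, and we extend $\wt g$ from $\Omega'$ to $N$. Let $\wt X$ be a vector field on $N$ which vanishes near $A'$ and points strictly into $\Omega$ along $\p\Omega$.

A component of $N\setminus(A'\cup\p\Omega)$ contained in $B'$ would have its boundary in $A'$. It would then be a relatively compact component of $M\setminus A'$, which is excluded. We may therefore apply Corollary \ref{control} to $A'$, with $\cN=\p\Omega$, $U=N\setminus B'$ and $t_*=0$.

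For large $k$, the field $X_k$ points strictly into $\Omega$ along $\p\Omega$. So the trajectories which start in $B'$ remain in $\Omega$, and the defect vanishes along them. Let $\xi$ be a cutoff function, equal to $1$ near $\Omega$ and supported in $\operatorname{int}\Omega'$. Put $w_k:=\xi(g_k-\wt g)$, and let $\Phi^k_t$ be the flow of $\xi X_k$ on $M$. Then (1) follows from \eqref{pullback}, and (2) from Corollary \ref{control}(1). Finally, (3) holds because $w_k\to0$ and $X_k\to0$ smoothly on $A'\times[0,T]$.
\end{proof}

\subsection{Proof of Theorem \ref{flex} by exhaustion}

Let $A_0:=A$, and let $A_1,A_2,\dots$ be admissible smooth domains exhausting $M$, with $A_j\subset\operatorname{int}A_{j+1}$ for $j\ge0$. To compare maps into $M$, we regard $M$ as a closed submanifold of a Euclidean space. Put $\delta_j:=2^{-j-1}\delta$.

We construct smooth families of metrics $g^j$ on $M\times[0,T]$, starting at $\wt g(0)$, such that $g^j$ is a Ricci flow near $A_j$. Along with them we construct compactly supported isotopies $\Psi^j$ of $M$. Begin with $g^0:=\wt g$ and $\Psi^0:=\id$. Given $g^j$ and $\Psi^j$, apply Lemma \ref{extend} to $g^j$, $A_j$ and $B=A_{j+1}$, and set
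\[
g^{j+1}(t):=(\Phi^k_t)^*\bigl(g^j(t)+w_k(t)\bigr),\qquad
\Psi^{j+1}_t:=\Psi^j_t\circ\Phi^k_t,\qquad
b^j:=(\Psi^j_T)_*w_k(T).
\]
By parts (2) and (3) of that lemma, we can take $k$ so large that
\begin{gather}
\|g^{j+1}-g^j\|_{C^{m+j}(A_j\times[0,T])}+\|\Psi^{j+1}-\Psi^j\|_{C^{m+j}(A_j\times[0,T])}\le\delta_j,\label{it1}\\
e^{-\delta_j}g^j\le g^j+w_k\le e^{\delta_j}g^j\quad\text{on }M\times[0,T],\label{it2}\\
\sum_{i\le m+j}|\n^ib^j|\le2^{-j-1}\eta\quad\text{on }M.\label{it3}
\end{gather}
We impose one more condition. For $i\ge1$, the families of embeddings of $A_i$ form an open set in $C^1(A_i\times[0,T])$. Once $\Psi^i$ is constructed, choose $\lambda_i>0$ such that this set contains the closed ball of radius $\lambda_i$ about $\Psi^i$. At each step $j\ge i$ we also require
\begin{equation}\label{it4}
\|\Psi^{j+1}-\Psi^j\|_{C^1(A_i\times[0,T])}\le2^{-j}\lambda_i .
\end{equation}

By \eqref{it1}, $g^j\to g$ and $\Psi^j\to\Psi$ locally smoothly on $M\times[0,T]$, and assertion (1) holds. By \eqref{it4}, each $\Psi_t$ embeds every $A_i$. It is thus an injective local diffeomorphism, that is, an open embedding. Next, we have
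\begin{equation}\label{push}
(\Psi^{j+1}_t)_*g^{j+1}(t)=(\Psi^j_t)_*\bigl(g^j(t)+w_k(t)\bigr).
\end{equation}
Induction and \eqref{it2} give $e^{-\delta}\wt g\le(\Psi^j_t)_*g^j\le e^\delta\wt g$. Pulling back and passing to the limit, we get assertion (2). In particular $g(t)$ is positive definite, and so it is a Ricci flow on all of $M$, starting at $\wt g(0)$. Finally, \eqref{push} shows that
\[
g^j(T)=(\Psi^j_T)^*\bigl(\wt g(T)+b^0+\dots+b^{j-1}\bigr).
\]
By \eqref{it3}, the bracket converges locally smoothly to a metric $g_1\ge e^{-\delta}\wt g(T)$ which satisfies assertion (3). \qed

\subsection{Proofs of Theorem \ref{main} and Corollary \ref{curv}}

If one Ricci flow begins where another ends, their concatenation is smooth. Indeed, the equation determines all one-sided time derivatives from the common metric.

Suppose that $g$ and $\Psi$ have been constructed on $[0,j]$, starting with $j=0$. Apply Theorem \ref{flex} on $[j,j+1]$ to the constant family $g(j)$, with $A=\emptyset$ and with $2^{-j-1}\delta$ in place of $\delta$. This continues the flow and yields embeddings $\Psi'_t$. We put $\Psi_t:=\Psi_j\circ\Psi'_t$ for $t\in[j,j+1]$. The estimates of Theorem \ref{flex}(2) multiply to \eqref{equiv}, which proves Theorem \ref{main}.

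By Gromov \cite{Gro}, every open manifold of dimension at least two carries a possibly incomplete metric of negative sectional curvature, and also one of positive sectional curvature. Apply Theorem \ref{flex} to the linear path from $g_0$ to such a metric, with $A=\emptyset$ and $m=2$. If the function $\eta$ is small enough, the sectional curvatures of $g_1$ have the same strict sign. So do those of $g(T)=\Psi_T^*g_1$. This proves Corollary \ref{curv}. \qed

\section{Flows with dense orbits}\label{dense-section}

Let $g,g'$ be metrics on an open set $K\subset\R^n$. We write $g\leads g'$ if, for every compact $K'\subset K$, there are Ricci flows near $K'$, each of finite duration at least $1$, which start at $g$ and whose final metrics converge smoothly on $K'$ to $g'$. This relation is preserved by pullback under open embeddings, and by locally smooth limits in $g'$.

It is also transitive. To see this, take a Ricci flow from $g'$ near $K'$, and extend it from a compact neighborhood $K''$ of $K'$ to a background pair $(\wt g,0)$ on a torus. Suppose that $g'_k\to g'$ smoothly on $K''$. Solve $P(h_k)=0$ with $h_k(0)=\xi(g_k'-g')$, where the cutoff $\xi$ equals $1$ near $K'$ and is supported in $\operatorname{int}K''$. By continuous dependence, $h_k$ exists on the whole time interval for large $k$ and tends smoothly to zero. The pair of $h_k$ has no defect on $K''$, and its vector field tends to zero. By \eqref{pullback} we obtain Ricci flows near $K'$ which start at $g'_k$ and converge to the given flow. If $g\leads g'$, we take the $g'_k$ to be final metrics of flows from $g$ and concatenate.

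\begin{lem}\label{flat}
Let $K\subset\R^n$ be an open ball and let $\iota,\iota':\ov K\to\R^n$ be smooth embeddings. Then $\iota^*\eu\leads\iota'^*\eu$ on $K$.
\end{lem}

\begin{proof}
Let $\cG$ be the set of diffeomorphisms $\chi$ of $\R^n$ with $\eu\leads\chi^*\eu$. By the properties above, $\cG$ is closed under composition, and it contains every diffeomorphism which is a locally smooth limit of its elements. Composing $\iota'$ with a reflection does not change $\iota'^*\eu$, so we may assume that $\iota$ and $\iota'$ have the same orientation. By the disc theorem \cite{Pal}, we then have $\iota'=\chi\circ\iota$, where $\chi$ is the time one map of a compactly supported, time dependent vector field. It suffices to show that $\chi\in\cG$.

\step{Step 1: Flows of harmonic vector fields.}
Let $Z$ be a complete vector field whose components are harmonic polynomials. We claim that its time one map lies in $\cG$.

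Choose harmonic polynomials $\varphi_i$ with $\p_i\varphi_i=-Z^i$, without summation. They are obtained by integrating in $x_i$ and adding a polynomial in the other variables. Put
\[
H:=\operatorname{diag}(\varphi_1,\dots,\varphi_n)-\frac{\varphi_1+\dots+\varphi_n}{n-2}\,I .
\]
Then $\Delta H=0$ and $\diver H-\frac12\nabla\tr H=-Z$. Let $\vartheta(t)$ be smooth, equal to $0$ for $t\le1$ and to $1$ for $t\ge2$. With background $(\eu,0)$, on a large ball $B_R$ and for small $\lambda>0$, consider the problem
\[
P(h)=0\ \text{ on }B_R\times\R,\qquad h=\lambda\vartheta H\ \text{ on }\p B_R\times\R,\qquad h=0\ \text{ for }t\le0 .
\]
We use H\"older spaces of bounded tensors on $\ov B_R\times\R$ which vanish for $t\le0$. The linearization of $P$ at zero is $\p_t-\Delta$. By the maximum principle and the Schauder theory \cite{Lie}, it is an isomorphism from the tensors in $C^{2+\alpha,1+\alpha/2}$ with zero boundary values onto $C^{\alpha,\alpha/2}$. The implicit function theorem gives a solution
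\[
h=\lambda H'+O(\lambda^2),
\]
where $H'$ solves the heat equation with boundary values $\vartheta H$. Moreover $H'(t)-H=O(e^{-ct})$. By interior estimates, both error bounds hold for every derivative on $B_{R/2}$, uniformly in $t\ge0$. In the same sense,
\[
-V(h)=\lambda Z+O(\lambda e^{-ct}+\lambda^2).
\]
The integral of this error over $[0,1/\lambda]$ is $O(\lambda)$. Fix a compact set, and take $R$ so large that its trajectories under $Z$ remain in $B_{R/4}$ up to time one. Let $\Phi_t$ be the flow of $-V(h)$. Near the compact set, $\Phi_{1/\lambda}$ converges smoothly to the time one map of $Z$ as $\lambda\to0$. Since $\Phi_t^*(\eu+h)$ is a Ricci flow starting at $\eu$ and $h=O(\lambda)$, the claim follows.

\step{Step 2: General diffeomorphisms.}
We argue as in \cite{AL}. Linear vector fields are covered by Step 1, so $SL(n,\R)\subset\cG$. Put $q_d:=\operatorname{Re}(x_2+ix_3)^d$. The real multiples of
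\[
q_d\,\p_1\quad(d\ge0),\qquad x_1q_{d-1}\,\p_1\quad(d\ge1)
\]
are complete and harmonic. Hence the flows of all their $SL(n,\R)$-conjugates lie in $\cG$.

These conjugates span the polynomial vector fields. This is clear in degree zero. Among the homogeneous fields of degree $d\ge1$, the divergence free ones form an irreducible representation of $SL(n,\R)$, which contains $q_d\p_1$. The quotient is the irreducible representation on homogeneous polynomials of degree $d-1$, and $x_1q_{d-1}\p_1$ has nonzero image in it.

Approximate the vector field generating $\chi$, in $C^m$ on a large ball, by one which is polynomial in space and piecewise constant in time. By the Lie--Trotter formula, the flow of a finite sum of vector fields is a locally smooth limit of compositions of the flows of the summands, wherever it is defined. Thus $\chi$ is a locally smooth limit of elements of $\cG$, and $\chi\in\cG$.
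\end{proof}

\begin{proof}[Proof of Theorem \ref{dense}]
We claim the following. Given metrics $g_0,g_1$ on $M$ and an admissible set $A\subset M$, there are Ricci flows on $M$, of duration at least $1$, which start at $g_0$ and whose final metrics converge smoothly on $A$ to $g_1$. Since the space of metrics has a countable base, the theorem then follows by concatenating countably many such flows.

Choose an open ball $K\supset A$ in $\R^n$, and regard $\ov K$ as a subset of a large flat torus $(N,\eu)$. Choose metrics $\hat g_0,\hat g_1$ on $N$ which agree with $g_0,g_1$ near $A$. We apply Corollary \ref{control} twice, with $T=1$, $\wt X=0$, $U=N\setminus\ov K$, and with both compact sets empty.

First take the linear path from $\hat g_0$ to $\eu$, and $t_*=0$. We get a Ricci flow on $K$ from $\hat g_0$ to $\Phi_1^*g_k(1)$, where $\Phi_1$ is a diffeomorphism of $N$ and $g_k(1)\to\eu$ smoothly. By Guenther, Isenberg and Knopf \cite{GIK}, a Ricci flow on a torus which starts sufficiently close to a flat metric exists for all time and converges smoothly to a flat metric. Fix $k$ so large that this applies to $g_k(1)$. The universal cover of the limit metric is Euclidean space, and $\Phi_1|_{\ov K}$ lifts to an embedding $\iota$ into it. Thus $\hat g_0\leads\iota^*\eu$ on $K$.

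Next take the linear path from $\eu$ to $\hat g_1$, and $t_*=1$. Denote the resulting pairs by $(g'_k,X'_k)$, and normalize the flow of $X'_k$ to be the identity at time $1$. We get Ricci flows on $K$ from $\iota_k^*\eu$ to $g'_k(1)$, where $\iota_k:\ov K\to\R^n$ is a lift of the flow map at time $0$. Moreover $g'_k(1)\to\hat g_1$ smoothly. By Lemma \ref{flat},
\[
\hat g_0\leads\iota^*\eu\leads\iota_k^*\eu\leads g'_k(1)\qquad\text{on }K,
\]
and hence $\hat g_0\leads\hat g_1$. This gives the required flows near $A$. With a cutoff function, each of them extends to a family of metrics on $M$ which starts at $g_0$. Theorem \ref{flex}(1) now proves the claim.
\end{proof}

\section{Open problems and future research directions}

The results above leave the following questions open.

\begin{enumerate}
\item Does Theorem \ref{dense} hold on every open manifold of dimension $n\ge3$? Can any metric be approximated in a prescribed time?
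\item Does the Ricci de Turck flow with fixed background $g_0$, as studied in \cite{MV}, have a solution on all of $M\times[0,T]$ for every metric $g_0$?
\item Can every metric on an open parallelizable manifold of dimension $n\ge3$ be evolved to an exactly flat metric in finite time?
\end{enumerate}

\end{document}
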